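\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\el}{el}
\DeclareMathOperator{\inv}{inv}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\uu}{\mathfrak u}
\newcommand{\vv}{\mathfrak v}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}[2]{{}^{#1}#2}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

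\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title[Two-generator subgroups of finite index]{Two-generator subgroups of finite index in arithmetic groups: the isotropic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that every arithmetic subgroup of an almost $\Q$-simple algebraic group of $\Q$-rank at least two contains a subgroup of finite index with two generators. The same is proved for a class of groups of $\Q$-rank one. Together these results cover all non-uniform lattices in split simple real Lie groups of rank at least two, and answer a question of Lubotzky for all these groups. Two generators were known to suffice for $\SL(n,\Z)$, and three for non-uniform lattices of higher rank in general. The proof compares two levels of a subgroup, one of which records its unipotent elements while the other is a Lie algebra.
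\end{abstract}

\section{Introduction}

In the paper \cite{Lub}, A.~Lubotzky studied the number of generators of small subgroups of finite index in a discrete group. He asked whether every subgroup of finite index in $\SL(n,\Z)$, $n\ge3$, contains a subgroup of finite index generated by two elements. The same question arises for any irreducible lattice in a semisimple Lie group of real rank at least two. A positive answer is in sharp contrast with free groups and surface groups, where the number of generators grows linearly with the index.

The present paper treats this question for non-uniform lattices. Here are the earlier results closest to ours.

$\bullet$ By the work of Tits \cite{TitsGen}, Vaserstein \cite{Vas}, Raghunathan \cite{RagGen} and Venkataramana \cite{Ven94}, in higher rank any arithmetic subgroups of two opposite maximal unipotent subgroups generate a subgroup of finite index.

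$\bullet$ In \cite{Ven87}, Venkataramana gave criteria for a Zariski dense subgroup to have finite index. They require it to contain lattices in the highest root subgroups.

$\bullet$ Sharma and Venkataramana \cite{SV} proved that every irreducible non-uniform lattice of higher rank has a subgroup of finite index with \emph{three} generators. As far as we know, this is the best general bound.

$\bullet$ Long and Reid \cite{LR} constructed infinitely many two-generator subgroups of finite index in $\SL(3,\Z)$.

$\bullet$ Meiri \cite{Meiri} answered the question for $\SL(n,\Z)$, $n\ge3$. His generators are explicit matrices, one of which is a transvection.

We lower the bound to the optimal value two for all arithmetic groups of $\Q$-rank at least two, whatever their type and field of definition, and for the corresponding $S$-arithmetic groups. We do the same in $\Q$-rank one under an additional condition. This condition always holds when the ambient real group is split simple of rank at least two, so the question is settled, for instance, for all non-uniform lattices in $\SL(n,\R)$ and $\Sp(2l,\R)$, where $n\ge3$ and $l\ge2$. The remaining groups of $\Q$-rank one and the cocompact lattices are not covered.

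The notions of tandem and level come from the papers \cite{Gv1,Gv2} by P.~Gvozdevsky on overgroups of subsystem subgroups in Chevalley groups. There a root element is considered together with the corresponding element of the Lie algebra, and such a pair is called a \emph{tandem}. A subgroup receives two levels: the elementary level records the root elements it contains, and the invariant level comes from the Lie algebra spanned by its tandems. To compare them, one adjusts the coefficients of a root element to a given group element so that the conjugate falls into a parabolic subgroup. In \cite{Gv2} the components of a level are submodules of blocks of root spaces, and need not be ideals.

In our situation the blocks are the relative root spaces. The new difficulty is that no subsystem subgroup is given: we start with a single root element, while the highest root space may have arbitrarily large dimension over $\Q$. We take the second generator in a suitable Bruhat cell. Then commutators of tandems define a linear operator on the highest root space that preserves the elementary level, and we show that for a generic generator a single orbit of this operator spans the space. The invariant level is generically the whole Lie algebra, and the comparison of levels finishes the proof. As in \cite{Gv2}, two configurations of long roots occur, of types $2A_1$ and $A_2$.

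Three further ideas are borrowed. Choosing one generator so that the first conjugates of the other lie in a common unipotent group is the starting point of \cite{Meiri}. Our Proposition~\ref{compare} is a variant of the criterion of \cite{Ven87}, and uses the Bruhat decomposition in the same way. In $\Q$-rank one we generate unipotent subgroups by conjugating with a torus element, as in \cite{SV}, and use an argument with the open Bruhat cell modelled on \cite{Ven94}.

The layout is as follows. Notation is fixed in \S\S\ref{basic} and \ref{specific}. The condition for rank one is discussed in \S\ref{condition}, and the levels in \S\ref{levels}. In \S\ref{plan} we state the main theorem and reduce it to three propositions, which are proved in \S\S\ref{sec2A1}--\ref{secrankone}. Corollaries are collected in \S\ref{special}, and open cases in \S\ref{open}.

\section{Basic notation}\label{basic}

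\subsection{Algebraic groups and roots}

Throughout, $G$ is a connected almost $\Q$-simple algebraic group of positive $\Q$-rank. Up to isogeny it is the Weil restriction of an absolutely almost simple group over a number field, so $G_\C$ may have several simple factors. Lie algebras of $\Q$-groups are vector spaces over $\Q$, and the subscript $\C$ denotes extension of scalars. We write $\act gy$ for conjugation and for the adjoint action. The structure theory used without reference can be found in \cite{BT}.

Let $A$ be a maximal $\Q$-split torus, $M$ its centraliser, and $\Phi$ the relative root system. It is irreducible, possibly non-reduced, and
$$
\g=\m\oplus\bigoplus_{\gamma\in\Phi}\g_\gamma .
$$
Coroots are regarded as elements of $\Lie A$. Fix a set $\Pi$ of simple roots, and let $B=MV$ and $B^-=MV^-$ be the corresponding opposite minimal parabolic $\Q$-subgroups. For $w\in W(\Phi)$, let $\dot w\in G(\Q)$ be a representative. For $\alpha\in\Pi$, let $G_\alpha$ be the subgroup generated by the unipotent subgroups attached to $\alpha$ and $-\alpha$.

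Absolute roots are taken with respect to a maximal torus of $M$ and a compatible order. Thus every absolute simple root restricts to zero or to an element of $\Pi$, and the highest root of every simple factor of $G_\C$ restricts to the highest root of $\Phi$.

The Lie algebra of a unipotent $\Q$-subgroup is called a \emph{unipotent subalgebra}. Two root spaces $\g_\gamma$, $\g_\mu$ lie in a common unipotent subalgebra unless $\mu$ is a negative multiple of $\gamma$.

\subsection{Arithmetic subgroups}

A subgroup of $G(\Q)$ is \emph{arithmetic} if it is commensurable with $G(\Z)$. This property is preserved by conjugation in $G(\Q)$. We use the following theorem from \cite{TitsGen,Vas,RagGen,Ven94}.

\begin{lem}\label{opposite}
Suppose that the real rank of $G$ is at least two. Then any arithmetic subgroups of $V$ and $V^-$ generate a group that contains an arithmetic subgroup of $G$.
\end{lem}

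\section{Specific notation}\label{specific}

\subsection{The grading by the highest root}

Let $\delta$ be the highest root of $\Phi$. The eigenspaces of $\ad\delta^\vee$ form a grading $\g=\bigoplus_{i=-2}^{2}\g(i)$. Put
$$
\z=\g(2)=\g_\delta,\qquad \uu=\g(1)\oplus\z,\qquad \uu^-=\g(-1)\oplus\g(-2).
$$
Let $P=LU\ge B$ be the parabolic subgroup with $\Lie L=\g(0)$ and $\Lie U=\uu$. Let $\dot s$ represent the reflection $s_\delta$. It reverses the grading, and $(u,l,u')\mapsto u\dot slu'$ is an open immersion of $U\times L\times U$ into $G$.

\begin{lem}\label{irreducible}
The following statements hold over $\Q$.
\begin{enumerate}
\item If $\Phi$ has rank at least two and is not of type $A_n$, then the $L$-module $\g(1)$ is irreducible.
\item If $\Phi=A_n$, $n\ge2$, then $\g(1)$ is a sum of two irreducible $L$-modules. For a root $\beta$ of degree one, $\g_\beta$ and $\g_{\delta-\beta}$ lie in different summands.
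\item If $\Phi=A_1$, then the $M$-module $\z$ is irreducible.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\alpha\in\Pi$ not be a root of $L$. Consider the sum of the spaces $\g_\gamma$ with $\gamma$ congruent to $\alpha$ modulo the span of the roots of $L$. Over $\C$ it is a sum of pairwise non-isomorphic irreducible $L$-modules, whose lowest weights are the absolute simple roots restricting to $\alpha$; see \cite{ABS}. The Galois group permutes these summands transitively, so the sum is irreducible over $\Q$. There is one such $\alpha$ in cases (1) and (3), and there are two in case (2). The last assertion of (2) is immediate in the usual coordinates.
\end{proof}

\subsection{Weyl elements}

Let $\gamma\in\Phi$ and $2\gamma\notin\Phi$. An element $y\in(\g_\gamma)_\C$ is called \emph{invertible} if $[y,y^-]=\gamma^\vee$ for some $y^-\in(\g_{-\gamma})_\C$. In this case
$$
w_\gamma(y)=\exp(y)\exp(-y^-)\exp(y)
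$$
normalises $A$, represents $s_\gamma$, and takes $y$ to $-y^-$.

\begin{lem}\label{weyl}
\begin{enumerate}
\item Every non-zero $y\in\g_\gamma$ is invertible, with $y^-$ rational. Its $M(\C)$-orbit is open in $(\g_\gamma)_\C$ and consists of invertible elements.
\item Let $y$ be invertible, $\mu\in\Phi$, $\mu-\gamma\notin\Phi\cup\{0\}$, and $k=-\mu(\gamma^\vee)$. Then $w_\gamma(y)$ acts on $(\g_\mu)_\C$ as $\pm(\ad y)^k/k!$.
\end{enumerate}
\end{lem}
\begin{proof}
By the graded Jacobson--Morozov theorem there is a rational $\mathfrak{sl}_2$-triple $(y,h,y^-)$ with $h\in\m$ and $y^-\in\g_{-\gamma}$. The element $h$ is tangent to a $\Q$-split torus commuting with $A$, so $h\in\Lie A$. It is orthogonal to $\ker\gamma$ under the Killing form and $\gamma(h)=2$. Hence $h=\gamma^\vee$. The representation theory of $\mathfrak{sl}_2$ gives $[\m,y]=\g_\gamma$, so the orbit is open. It also gives (2), because $\g_\mu$ consists of lowest weight vectors of weight $-k$.
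\end{proof}

In particular, for non-zero $e\in\z$ the map $\ad e\colon\g(-1)\to\g(1)$ is bijective.

\subsection{Bruhat cells}

Let $X_w$ be the Zariski closure of $B\dot wB$. It is irreducible, the cell $B\dot wB$ is open in it, and the rational points of the cell form the set $B(\Q)\dot wB(\Q)$.

\begin{lem}\label{cells}
Suppose that the root $w\delta$ is negative.
\begin{enumerate}
\item There are subalgebras $\vv_1,\dots,\vv_N$, each unipotent and a sum of root spaces, such that
$$
\varphi\colon\vv_1\times\dots\times\vv_N\to X_w,\qquad (x_j)\mapsto\exp x_1\cdots\exp x_N,
$$
is dominant. Every arithmetic subgroup meets $X_w$ in a Zariski dense subset.
\item The elements $a\in X_w$ for which the spaces $\act{a^j}{\z}$, $j\ge0$, generate the Lie algebra $\g_\C$ form a non-empty open subset.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The subalgebra generated by all $\g_{\pm\alpha}$, $\alpha\in\Pi$, is normalised by $\m$, and together with $\m$ it generates $\g$. So it is an ideal, and equals $\g$. Since $[\g_\alpha,\g_{-\alpha'}]=0$ for distinct simple roots, its component of weight zero is
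\begin{equation}\label{msum}
\m=\sum_{\alpha\in\Pi}[\g_\alpha,\g_{-\alpha}].
\end{equation}
Thus $M$ is the product of its normal subgroups $(M\cap G_\alpha)^\circ$.

Let $w=s_{\alpha_1}\cdots s_{\alpha_k}$ be a reduced expression. All simple roots occur in it, for otherwise $w$ would preserve the coefficient of some simple root in $\delta$. The variety $X_w$ is the closure of the product of the parabolic subgroups $G_{\alpha_i}B$, that is, of $G_{\alpha_1}\cdots G_{\alpha_k}MV$. As $M$ normalises every $G_\alpha$, the factor $M$ is absorbed by the preceding ones. Hence
$$
X_w=\overline{G_{\alpha_1}\cdots G_{\alpha_k}V}.
$$
Each $G_\alpha$ is a finite product of copies of the two unipotent subgroups that generate it. This gives $\varphi$. A suitable lattice in the source of $\varphi$ is mapped into the given arithmetic subgroup, and a lattice is Zariski dense.

(2) Openness is clear. Let $Y\in\m_\C+\sum_{\alpha\in\Pi}(\g_{-\alpha})_\C$. By \eqref{msum} we can write $Y=\sum Y_i$ with $Y_i\in(\Lie G_{\alpha_i})_\C$. The curve $a(t)=\prod\exp(tY_i)$ lies in $X_w$, and $(\Ad a(t)-1)/t\to\ad Y$ as $t\to0$. Therefore it suffices to find $Y$ such that the spaces $(\ad Y)^j\z_\C$ generate $\g_\C$.

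We may treat each simple factor of $\g_\C$ separately. Its highest root vector $v_0$ lies in $\z_\C$. Take $Y=h+f$, where $f$ is the sum of the negative Chevalley generators, and $h$ is an element of the Cartan subalgebra on which the simple roots are real and negative and all roots take distinct values. Then $Y$ is conjugate to $h$. The factor has a basis of weight vectors, containing $v_0$, in which the negative Chevalley generators act by matrices with non-negative entries. This is Lusztig's canonical basis; see \cite{Geck} for an elementary construction.

For an absolute root $\gamma$, let $\psi$ be the linear form that satisfies $\psi\circ\ad Y=\gamma(h)\psi$ and equals $1$ on the basis vector of weight $\gamma$. On a basis vector $v$ of weight $\mu\ne\gamma$ it is determined by the recursion
$$
(\gamma-\mu)(h)\,\psi(v)=\psi([f,v]).
$$
So $\psi(v)=0$ unless $\mu>\gamma$, and in the latter case $(\gamma-\mu)(h)>0$. By induction $\psi(v)\ge0$, with strict inequality if some $(\ad f)^jv$ involves the basis vector of weight $\gamma$. This happens for $v=v_0$, because $v_0$ generates the adjoint module under the negative Chevalley generators and no cancellation is possible.

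Hence $v_0$ has a non-zero component in every root space of the Cartan subalgebra containing $Y$. The eigenvalues of $\ad Y$ on these root spaces are distinct and non-zero. So the span of the vectors $(\ad Y)^jv_0$ contains all of them, and they generate the factor.
\end{proof}

\section{The condition in rank one}\label{condition}

In this section $\Phi$ has rank one, so that $P=B$ and $L=M$. For non-zero $z\in\z$ let $C_z$ be the identity component of the centraliser of $z$ in $M$. It is also the identity component of the centraliser in $G$ of the triple $(z,\delta^\vee,z^-)$, and hence it is reductive. We shall impose the following condition.
\begin{equation}
\begin{split}
&\text{For some non-zero }z\in\z\text{ the group }C_z\text{ is non-trivial,}\\
&\text{and its arithmetic subgroups are Zariski dense in it.}
\end{split}\tag{$*$}
\end{equation}
Under this condition $C_z(\R)$ is not compact. As $C_z$ commutes with $A$ and meets it in a finite group, the real rank of $G$ is then at least two.

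\begin{lem}\label{weights}
Let $T$ be a maximal torus of $C_z$ and $\mathfrak t=\Lie T$. Over $\C$ the following holds.
\begin{enumerate}
\item The fixed subalgebra of $T$ is $\g^T=\mathfrak t\oplus\s$, where $\s$ contains $z$ and is a direct sum of copies of $\mathfrak{sl}_2$ whose roots $\pm\gamma_1,\dots,\pm\gamma_r$ have degrees $\pm2$.
\item Zero is not a weight of $T$ on $\g(1)$. On each of $\g(1)$ and $\z$, every non-zero weight of $T$ has multiplicity one.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The algebra $\g^T$ is reductive and contains the triple. The centraliser of the triple in $\g^T$ is $\mathfrak t$, by the maximality of $T$. So $\mathfrak t$ is the centre of $\g^T$, and $z$ is a distinguished nilpotent element of $\s=[\g^T,\g^T]$. Distinguished elements are even \cite[\S8.2]{CM}. Hence $\s$ is a sum of three-dimensional modules for the triple, and the automorphism $\Ad w_\delta(z)$ acts on $\s\cap\g(0)$ as $-1$. It follows that $\s\cap\g(0)$ is abelian, so it is a Cartan subalgebra of $\s$. All roots of $\s$ have degree $\pm2$. Thus no sum of two positive roots is a root, which proves (1).

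(2) The first assertion follows from (1). Consider the roots of $\g_\C$ with respect to the Cartan subalgebra $\mathfrak t\oplus(\s\cap\g(0))$. The $\gamma_i$ form an orthogonal basis of the annihilator of $\mathfrak t$. Write a root $\mu$ of positive degree as $\mu'+\sum c_i\gamma_i$, with $\mu'$ orthogonal to all $\gamma_i$. Then $c_i\ge0$, since otherwise $\mu+\gamma_i$ would be a root of degree at least three.

Suppose that distinct roots $\mu,\nu$ of the same positive degree have the same non-zero restriction to $\mathfrak t$. Then $\mu'=\nu'\ne0$, and $(\mu,\nu)\ge(\mu',\mu')>0$. So $\mu-\nu$ is a root of degree zero that vanishes on $\mathfrak t$. This contradicts (1).
\end{proof}

\section{Level computation}\label{levels}

In this section $H$ is an arbitrary subgroup of $G(\Q)$.

\subsection{Tandems and the two levels}

We adapt the definitions of \cite{Gv1,Gv2}, allowing all unipotent elements and working up to commensurability.

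\begin{defn}
A \emph{tandem} of $H$ is a pair $(\exp y,y)$, where $y\in\g$ is nilpotent and $\exp y\in H$. The \emph{elementary level} $\el(H)$ is the set of rational multiples of the second components of the tandems. The \emph{invariant level} $\inv(H)$ is the linear span of this set.
\end{defn}

Both levels are stable under $H$, and $\el(\act gH)=\act g{\el(H)}$ for $g\in G(\Q)$.

\begin{lem}\label{malcev}
Let $\vv$ be a unipotent subalgebra. Then $\el(H)\cap\vv$ is a Lie subalgebra over $\Q$. If it equals $\vv$, then $H$ contains an arithmetic subgroup of $\exp\vv$.
\end{lem}
\begin{proof}
Let $y_1,\dots,y_k\in\vv$ be second components of tandems, and let $\vv'$ be the subalgebra they generate. By Mal'cev's theory \cite[Ch.~II]{RagBook}, the elements $\exp y_i$ generate an arithmetic subgroup of $\exp\vv'$, and every rational point of $\exp\vv'$ has a power in this subgroup.
\end{proof}

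\begin{lem}\label{invariant}
The space $\inv(H)$ is a Lie subalgebra. If it equals $\g$, then $H$ is Zariski dense in $G$.
\end{lem}
\begin{proof}
For $y\in\el(H)$, the element $\exp(ty)$ lies in $H$ for infinitely many integers $t$. Hence $\ad y$ preserves $\inv(H)$, and $y$ belongs to the Lie algebra of the Zariski closure of $H$.
\end{proof}

\subsection{Comparison of the levels}

\begin{defn}
An element of $\g(1)$ is \emph{admissible} if it is conjugate under $L(\Q)$ to an element of some $\g_\beta$ with $2\beta\ne\delta$. The group $H$ is \emph{rich} if $\z\subseteq\el(H)$ and the admissible elements of $\el(H)$ generate the $L$-module $\g(1)$.
\end{defn}

\begin{prop}\label{compare}
Let $\Phi$ have rank at least two. If $H$ is rich and $\inv(H)=\g$, then $H$ contains an arithmetic subgroup of $G$.
\end{prop}
\begin{proof}
Put $\sigma=\el(H)\cap\g(1)$; this is a subspace by Lemma~\ref{malcev}. Take an admissible $y\in\sigma$ and an element $h=u\dot slu'$ of $H$ in the open cell.

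We adjust $y$ to $h$ by setting $y'=\act{u'^{-1}}y$. Since $y'\in y+\z$, we have $y'\in\el(H)$. For $g=u\dot sl$ it follows that
$$
\act gy=\act h{y'}\in\el(H),\qquad \act g{\g_{-\delta}}=\z\subseteq\el(H).
$$
By admissibility, $y$ and $\g_{-\delta}$ lie in a common unipotent subalgebra. Therefore so do $\act gy$ and $\z$, and Lemma~\ref{malcev} gives $[\z,\act gy]\subseteq\el(H)$. This subspace equals $\act u{[\z,\act{\dot sl}y]}$. It lies in $\uu$ and is congruent to $[\z,\act{\dot sl}y]\subseteq\g(1)$ modulo $\z$. Thus
$$
[\z,\act{\dot sl}y]\subseteq\sigma.
$$
By Lemma~\ref{invariant}, $H$ is Zariski dense, so the components $l$ of its elements are Zariski dense in $L$. The inclusion therefore holds for all $l$. As $H$ is rich, we obtain $\sigma\supseteq[\z,\g(-1)]=\g(1)$. Hence $\uu\subseteq\el(H)$.

Fix one element $h=u\dot slu'\in H$. Since $\act h\uu=\act u{\uu^-}$, the elementary level of $H'=u^{-1}Hu$ contains $\uu$ and $\uu^-$. The space $\uu+\uu^-+[\uu,\uu^-]$ is an ideal, so it equals $\g$. Consequently, for a root $\gamma$ of degree zero, $\g_\gamma$ is a sum of spaces $[\g_\mu,\g_\nu]$ with $\g_\mu\subseteq\uu$, $\g_\nu\subseteq\uu^-$ and $\mu+\nu=\gamma$. Such roots $\mu,\nu$ are not proportional. By Lemma~\ref{malcev}, $\el(H')$ contains every root space, and $H'$ contains arithmetic subgroups of $V$ and $V^-$. Now apply Lemma~\ref{opposite}.
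\end{proof}

\section{Where do we stand?}\label{plan}

By Proposition~\ref{compare}, in rank at least two we need a pair of elements that generates a rich group with full invariant level. Lemma~\ref{cells} takes care of the invariant level as soon as the group is rich. So the remaining task is to obtain richness from a single root element, and to find a substitute in rank one. This will give our main result.

\begin{thm}\label{main}
Let $G$ be a connected almost $\Q$-simple algebraic group. Assume that its $\Q$-rank is at least two, or that its $\Q$-rank is one and the condition $(*)$ holds. Then every arithmetic subgroup of $G$ contains a subgroup of finite index generated by two elements.
\end{thm}

A subgroup of finite index in an arithmetic group is arithmetic. So the theorem provides two-generator subgroups of finite index inside every subgroup of finite index.

\begin{defn}
A \emph{seed} is a triple $(w,y,X^\circ)$, where $w\in W(\Phi)$, the root $w\delta$ is negative, $y$ lies in a root space of $\g$, and $X^\circ$ is a non-empty open subset of $B\dot wB$ with the following property. Every subgroup $H\le G(\Q)$ that meets $X^\circ$ and satisfies $y\in\el(H)$ is rich.
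\end{defn}

The theorem follows from three propositions. In them $B_2$ is regarded as $C_2$.

\begin{prop}\label{prop2A1}
If $\Phi$ is of type $C_n$ or $BC_n$, $n\ge2$, then there is a seed.
\end{prop}

\begin{prop}\label{propA2}
If $\Phi$ is of any other type of rank at least two, then there is a seed.
\end{prop}

\begin{prop}\label{proprankone}
Theorem~\ref{main} holds if $\Phi$ has rank one.
\end{prop}

\begin{proof}[Deduction of Theorem~\ref{main}]
Let $\Phi$ have rank at least two, and let $(w,y,X^\circ)$ be a seed. Let $X'$ be the intersection of $X^\circ$ with the open set of Lemma~\ref{cells}(2). It is non-empty because $X_w$ is irreducible. We claim that
\begin{equation}
\begin{split}
&\text{for any rational }a\in X'\text{ and any integer }k\ge1,\text{ the group}\\
&H=\langle a,\exp(ky)\rangle\text{ contains an arithmetic subgroup of }G.
\end{split}\tag{$\#$}
\end{equation}
Indeed, $H$ is rich. The subalgebra $\inv(H)$ contains all $\act{a^j}\z$, so it equals $\g$, and Proposition~\ref{compare} applies.

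Given an arithmetic subgroup $\Gamma$, choose $a\in\Gamma\cap X'$ by Lemma~\ref{cells}(1), and choose $k$ with $\exp(ky)\in\Gamma$. Then $H$ has finite index in $\Gamma$.
\end{proof}

\section{A $2A_1$-construction}\label{sec2A1}

Here we prove Proposition~\ref{prop2A1}. The second generator will move $\z$ to the root space of a long root orthogonal to $\delta$.

\subsection{The operator}

In the usual coordinates $\delta=2\eps_1$. Put
$$
\beta=\eps_1+\eps_2,\qquad w=s_\beta s_{2\eps_2},\qquad \mathfrak i=\g_\beta\oplus\z.
$$
Then $w\delta=-2\eps_2$ is negative and $w\beta=\eps_1-\eps_2$. The space $\mathfrak i$ is stable under $B$. The space
$$
\vv=\mathfrak i\oplus\act{\dot w}{\mathfrak i}
=\g_{\eps_1+\eps_2}\oplus\g_{2\eps_1}\oplus\g_{\eps_1-\eps_2}\oplus\g_{-2\eps_2}
$$
is a unipotent subalgebra, and $[\mathfrak i,[\mathfrak i,\vv]]\subseteq\z$.

Fix a non-zero $y\in\g_\beta$. If $a=p_1\dot wp_2$ with $p_i\in B$, then $\mathfrak i+\act a{\mathfrak i}=\act{p_1}\vv$. Therefore the formula
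$$
\tau_a(x)=[y,[y,\act ax]]
$$
defines a linear map $\mathfrak i\to\z$. Let $X^\circ$ be the set of all $a\in B\dot wB$ for which the vectors $\tau_a^j(y)$, $j\ge1$, span $\z$. It is open.

\begin{lem}\label{cyclic2A1}
The set $X^\circ$ is non-empty.
\end{lem}
\begin{proof}
We work over $\C$. Choose a Weyl element $n$ for the root $2\eps_2$; it centralises $\z$. Consider
$$
a=w_\beta(y)^{-1}\,n\,m\exp(v),\qquad m\in M,\quad v\in\g_{\eps_1-\eps_2}.
$$
This element lies in $B\dot wB$. By Lemma~\ref{weyl}, $(\ad y)^2$ coincides on $\g_{-2\eps_2}$ with $\pm2\Ad w_\beta(y)$. Hence
$$
\tau_a(x)=\pm2\,\act mx\qquad(x\in\z).
$$
Further, $\act{\exp v}y=y+[v,y]$ with $[v,y]\in\z$, and $(\ad y)^2$ annihilates $\g_{w\beta}$. So $\tau_a(y)=\pm2\,\act m{[v,y]}$.

The space $\z$ is a sum of distinct absolute root spaces, so we can choose $m$ with distinct eigenvalues on it. The map $\ad y\colon\g_{\eps_1-\eps_2}\to\z$ is surjective, because $(\ad y)^2\colon\g_{-2\eps_2}\to\z$ is. So we can choose $v$ such that $[v,y]$ is a cyclic vector for $m$. Then $a\in X^\circ$.
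\end{proof}

\subsection{The proof of Proposition~\ref{prop2A1}}

Let $a\in H\cap X^\circ$ and $y\in\el(H)$. Write $a=p_1\dot wp_2$ with $p_i\in B(\Q)$. For $x\in\el(H)\cap\mathfrak i$, both $y$ and $\act ax$ belong to $\el(H)\cap\act{p_1}\vv$. By Lemma~\ref{malcev}, the subspace $\el(H)\cap\mathfrak i$ is stable under $\tau_a$. It contains $y$, and hence it contains $\z$. Finally, $y$ is admissible and generates $\g(1)$ by Lemma~\ref{irreducible}. Thus $H$ is rich. \qed

\section{An $A_2$-construction}\label{secA2}

Here we prove Proposition~\ref{propA2}. Now $\Phi$ is reduced and has a long root $\beta$ of degree one. The root $\beta'=\delta-\beta$ is also long and of degree one, and $\Delta=\{\pm\beta,\pm\beta',\pm\delta\}$ is a closed subsystem of type $A_2$.

\subsection{The operator}

Put $w=s_\delta s_{\beta'}$. Then $w\delta=-\beta'$ is negative and $w^{-1}\delta=-\beta$. For $a=p_1\dot wp_2$ with $p_i\in B$, we have
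\begin{equation}\label{position}
\begin{aligned}
\act a\z&=\act{p_1}{\g_{-\beta'}},&\qquad [\z,\act a\z]&\subseteq\act{p_1}{\g_\beta}\subseteq\uu,\\
\act{a^{-1}}\z&=\act{p_2^{-1}}{\g_{-\beta}},&\qquad [\z,\act{a^{-1}}\z]&\subseteq\act{p_2^{-1}}{\g_{\beta'}}\subseteq\uu.
\end{aligned}
\end{equation}
Since $[\uu,\uu]\subseteq\z$, for every $e\in\z$ the formula
$$
\tau_{a,e}(x)=\big[[e,\act ax],[e,\act{a^{-1}}e]\big]
$$
defines a linear operator on $\z$. We first describe a torus element that will serve as a model for it.

\begin{lem}\label{stabiliser}
Over $\C$, there are an invertible $f\in\g_{-\beta}$ and an element $m\in M$ such that $m$ fixes $f$ and has distinct eigenvalues on $\z$.
\end{lem}
\begin{proof}
The root subgroups of $\Delta$ generate an almost $\Q$-simple group with relative root system $A_2$. By the classification of Tits \cite{TitsClass}, its index is ${}^1\!A^{(d)}_{3d-1,2}$ or ${}^1\!E^{28}_{6,2}$, up to Weil restriction. Take $f$ generic, and consider one complex simple factor of this group.

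In the first case the factor is $\SL(V_1\oplus V_2\oplus V_3)$ up to isogeny, with $\dim V_i=d$. We may assume that the component of $f$ is an isomorphism $V_1\to V_2$ and that the component of $\z$ is $\Hom(V_3,V_1)$. The element $(t_1,ft_1f^{-1},t_3)$ fixes $f$ and acts on $\z$ by $x\mapsto t_1xt_3^{-1}$. For generic diagonal $t_1,t_3$ its eigenvalues are distinct, and multiplying it by a scalar we make its determinant equal to $1$.

In the second case the anisotropic kernel becomes $\Spin_8$. It acts on the components of $\g_{-\beta}$ and $\z$ by two different eight-dimensional representations. The stabiliser of the non-isotropic vector $f$ is $\Spin_7$. It acts on $\z$ by the spin representation, whose eight weights are distinct.

Finally, each factor has a one-parameter subgroup in $M$ that fixes $\g_{-\beta}$ and acts on its own component of $\z$ by non-trivial scalars. Using these subgroups we separate the eigenvalues that come from different factors.
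\end{proof}

\begin{lem}\label{cyclicA2}
There are a rational $e\in\z$ and a non-empty open subset $X^\circ$ of $B\dot wB$ such that $e$ is a cyclic vector of $\tau_{a,e}$ for all $a\in X^\circ$.
\end{lem}
\begin{proof}
The condition on the pair $(a,e)\in B\dot wB\times\z$ is open. If one complex pair satisfies it, then the first components of suitable pairs exist for all $e$ in a non-empty open subset of $\z_\C$, and this subset has a rational point. So we may work over $\C$.

Take $f$ and $m$ from Lemma~\ref{stabiliser}. Choose $e\in\z$ that is invertible and cyclic for $m$; both conditions hold on non-empty open sets. By Lemma~\ref{weyl}, the element $y=[e,f]=\pm\act{w_\delta(e)}f$ of $\g_{\beta'}$ is invertible. Put
$$
n=w_{\beta'}(y)\,w_\delta(e),\qquad a=n^{-1}m .
$$
Then $n$ represents $w^{-1}$, so $a\in B\dot wB$. Applying Lemma~\ref{weyl} twice, we get
$$
\act nx=\pm[[e,x],y]\qquad(x\in\g_{-\beta'}).
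$$
Since $[e^-,f]=0$ and $[\delta^\vee,f]=-f$, the same lemma gives
$$
\act ne=-\act{w_{\beta'}(y)}{e^-}=\pm[e^-,[e,f]]=\pm f.
$$
Hence $\act{a^{-1}}e=\pm\act{m^{-1}}f=\pm f$, and $[e,\act{a^{-1}}e]=\pm y$. For $x\in\z$ we now obtain
$$
\tau_{a,e}(x)=\pm[[e,\act ax],y]=\pm\act{na}x=\pm\act mx,
$$
with a sign independent of $x$. Thus $e$ is cyclic for $\tau_{a,e}$.
\end{proof}

\subsection{The proof of Proposition~\ref{propA2}}

We show that $(w,e,X^\circ)$ is a seed. Let $a\in H\cap X^\circ$ and $e\in\el(H)$, and write $a=p_1\dot wp_2$ with $p_i\in B(\Q)$.

By \eqref{position}, each of the pairs $\z,\act a\z$ and $\z,\act{a^{-1}}\z$ lies in a unipotent subalgebra. So for $x\in\el(H)\cap\z$ the elements $[e,\act ax]$ and $[e,\act{a^{-1}}e]$ belong to $\el(H)\cap\uu$, and so does their bracket. Thus the subspace $\el(H)\cap\z$ is stable under $\tau_{a,e}$. It contains $e$, and therefore it equals $\z$.

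The elements $[e,\act ae]\in\act{p_1}{\g_\beta}$ and $[e,\act{a^{-1}}e]\in\act{p_2^{-1}}{\g_{\beta'}}$ are non-zero by the remark after Lemma~\ref{weyl}. Their components in $\g(1)$ belong to $\el(H)$, since $\z\subseteq\el(H)$. These components are conjugate under $L(\Q)$ to non-zero elements of $\g_\beta$ and $\g_{\beta'}$. So they are admissible, and by Lemma~\ref{irreducible} they generate $\g(1)$. \qed

\section{A construction in rank one}\label{secrankone}

Here we prove Proposition~\ref{proprankone}. One generator will be semisimple, and the other will be chosen so that it conjugates the first into $P$ without lying in $P$ itself.

\subsection{The semisimple generator}

Let $z$ be as in $(*)$, and let $\Gamma$ be an arithmetic subgroup. Passing to a subgroup of finite index, we may assume that $\Gamma$ is neat \cite[\S17]{Borel}. Then every cyclic subgroup of $\Gamma$ has connected Zariski closure.

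Consider the elements $\theta\in C_z$ that lie in a maximal torus $T$ of $C_z$ and take distinct values on distinct weights of $T$ in $\g_\C$. They contain a non-empty open subset of $C_z$. By $(*)$ we can fix such an element $\theta\in\Gamma$. The torus $T$ is the connected centraliser of $\theta$ in $C_z$, so it is defined over $\Q$.

We shall take $H=\langle\theta,a\rangle$, where
$$
a=c\exp(x),\qquad c\in\Gamma\text{ commutes with }\theta,\quad x\in\uu,\quad \exp x\in\Gamma .
$$
Then $\n=\el(H)\cap\uu$ is a $\theta$-stable subalgebra, and
\begin{equation}\label{commutator}
\theta^{-1}a^{-1}\theta a=\exp(-\act{\theta^{-1}}x)\exp(x)\in H\cap U.
\end{equation}
It suffices to arrange that $\n=\uu$ and $H\not\subseteq P$. Indeed, in rank one $\act hP$ is opposite to $P$ for every rational $h\notin P$, so Lemma~\ref{opposite} then applies to a conjugate of $H$.

\subsection{The case $\Phi=BC_1$}

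By Lemma~\ref{weights}, the eigenvalues of $\theta$ on $\g(1)$ are distinct and different from $1$. Let $x\in\g(1)$ be a cyclic vector for $\theta$, scaled so that $\exp x\in\Gamma$. Let $c\in\Gamma$ be a non-trivial power of $\exp(z^-)$. Then $a\notin P$.

The logarithm of \eqref{commutator} is congruent modulo $\z$ to $x-\act{\theta^{-1}}x$, which is again a cyclic vector. Hence $\n+\z=\uu$. Since $\z=[\g(1),\g(1)]$, we get $\n=\uu$.

\subsection{The case $\Phi=A_1$}

Now $\uu=\z$ is abelian. Write $\uu=\uu^T\oplus\uu'$, where $\uu'=(\Ad\theta-1)\uu$ is the sum of the non-zero weight spaces. We have $\uu'\ne0$, for otherwise $T$ would centralise $\uu$ and $\uu^-$, which generate $\g$. By Lemma~\ref{weights}, we can take for $x$ a cyclic vector of $\theta$ in $\uu'$. Then \eqref{commutator} shows that $\uu'\subseteq\n$, whatever $c$ is.

\smallskip
\noindent\textbf{Step 1:} for a suitable $c$ we have $\inv(H)=\g$.

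Let $G'$ be the derived subgroup of the centraliser of $T$. By Lemma~\ref{weights} it is generated by unipotent $\Q$-subgroups, so $\Gamma\cap G'$ is Zariski dense in it. Let $N$ be the $G'$-submodule of $\g$ generated by $\uu'$. We claim that the open condition
\begin{equation}\label{span}
\sum_{j\ge0}\act{c^j}{\uu'}=N
\end{equation}
holds for some $c\in G'(\C)$.

Let $T_1$ be a maximal torus of $G'$. Then $TT_1$ is a maximal torus of $G$, and $N_\C$ is a sum of its root spaces. For a generic $g\in G'(\C)$, the space $\act{g^{-1}}{\uu'_\C}$ has non-zero projection to each of them. Take $t\in T_1$ such that $T$ and $t$ together separate the roots, and put $c=gtg^{-1}$. The left-hand side of \eqref{span} is stable under $T$ and $c$, and hence equals $N_\C$. This proves the claim.

Fix $c\in\Gamma\cap G'$ satisfying \eqref{span}. The subalgebra $\inv(H)$ contains $x$ and is stable under $a$. So it is stable under $c=a\exp(-x)$, and it contains $N$. Let $\mathfrak h$ be the subalgebra generated by $N$. It is normalised by $\g^T$. Since $w_\delta(z)\in G'$, the subalgebra $\mathfrak h+\g^T$ contains both $\uu$ and $\uu^-$, so it equals $\g$. Thus $\mathfrak h$ is a non-zero ideal defined over $\Q$, and $\inv(H)=\mathfrak h=\g$.

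In particular, $H$ is Zariski dense and is not contained in $P$.

\smallskip
\noindent\textbf{Step 2:} $\n=\uu$.

Take $\dot s=w_\delta(z)$; it commutes with $\theta$. Let $h=u\dot slu'\in H$, where $u'=\exp v$, and let $v'$ be the component of $v$ in $\uu'$. The set $\Lambda=\{y\in\uu'\colon\exp y\in H\}$ is a $\theta$-stable lattice in $\uu'$. The class of $v'$ in $\uu'/\Lambda$ has a finite $\theta$-orbit, so for some $k\ge1$
$$
u'^{-1}\theta^ku'=\exp(\act{\theta^k}{v'}-v')\,\theta^k\in H.
$$
This element is adjusted to $h$: its conjugate by $h$ is $u\,(\act{\dot sl}{\theta^k})\,u^{-1}$, which lies in $P$. It follows that $\n$ is stable under $\act{\dot sl}{\theta^k}$, and by neatness under $\act{\dot sl}\theta$. The elements $l$ obtained in this way are Zariski dense in $M$. Therefore $\n_\C$ is stable under all $M$-conjugates of $\theta$.

These conjugates generate a connected normal subgroup $M_1$ of $M$. As $M$ is reductive, it is the product of $M_1$ and the centraliser of $M_1$. So every $M$-conjugate of $\theta$ has the form $\act g\theta$ with $g\in M_1$, and
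$$
(\Ad\act g\theta-1)\uu_\C=\act g{\uu'_\C}\subseteq\n_\C .
$$
The sum of these spaces is a non-zero $M$-submodule defined over $\Q$. By Lemma~\ref{irreducible} it is $\uu_\C$. This completes the proof of Proposition~\ref{proprankone}, and of Theorem~\ref{main}. \qed

\section{Special cases and corollaries}\label{special}

\subsection{Lattices in split groups}

\begin{cor}\label{split}
Let $\mathbf G$ be a connected almost simple real algebraic group that is split and of rank at least two. Then every non-uniform lattice in $\mathbf G(\R)$ contains a subgroup of finite index generated by two elements.
\end{cor}
\begin{proof}
By the arithmeticity theorem \cite[Ch.~IX]{Margulis}, the image of the lattice in the adjoint group is commensurable with $G(\Z)$ for an isotropic $\Q$-form $G$ of that group. Generators can be lifted through the finite kernel. So it suffices to check $(*)$ when $G$ has $\Q$-rank one.

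Start with any non-zero element of $\z$, and apply Lemma~\ref{weights}. With respect to a maximal torus of $M_\C$, this element is a sum of root vectors for the linearly independent roots $\gamma_1,\dots,\gamma_r$, and $T=(\bigcap\ker\gamma_i)^\circ$ is a maximal torus of its centraliser in $M$. We have $T\ne1$, since $\g_\C$ is not a sum of copies of $\mathfrak{sl}_2$.

Conjugating by $M(\C)$, we can make the maximal torus of $M$ split over $\R$ and the root vectors real. We obtain $z_0\in\z\otimes\R$ whose connected centraliser in $M$ is non-trivial and $\R$-split. The $M(\R)$-orbit of $z_0$ is open, so it contains a rational point $z$.

The group $C_z$ is $\R$-split. It is $\Q$-anisotropic, because $A$ does not fix $z$. Arithmetic subgroups are Zariski dense in its derived group by the Borel density theorem. In its connected centre they are cocompact, and a cocompact subgroup of an $\R$-split torus is Zariski dense. Thus $(*)$ holds.
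\end{proof}

The condition $(*)$ is not confined to split groups. For example, let $G$ be the Weil restriction of $\SO(q)$, where $q$ is a quadratic form of dimension at least six and Witt index one over a number field. Suppose that $q$ has Witt index at least two at some archimedean place. Then $\z$ is the anisotropic part of $q$, and $C_z$ is the Weil restriction of $\SO(z^\perp)$. We can choose $z$ so that $z^\perp$ is isotropic at this place, and then $(*)$ follows from the Borel density theorem.

\subsection{$S$-arithmetic groups}

\begin{cor}\label{Sarith}
Let $G_1$ be a connected absolutely almost simple group over a number field $K$, of $K$-rank at least two. Let $S$ be a finite set of places containing the archimedean ones. Then every $S$-arithmetic subgroup $\Gamma$ of $G_1(K)$ contains a subgroup of finite index generated by two elements.
\end{cor}
\begin{proof}
We may assume that $G_1$ is simply connected and $\Gamma\le G_1(\OO_S)$. Let $S_f$ be the set of finite places in $S$. Apply $(\#)$ to the Weil restriction $G$ of $G_1$. The spaces $\vv_j$ of Lemma~\ref{cells} are vector spaces over $K$, and $\varphi$ is polynomial over $K$. There is an $\OO$-lattice $\Lambda$ in $\prod\vv_j$ such that $\varphi(\OO_S\Lambda)\subseteq\Gamma$.

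The $K$-polynomial $F(x)=\tr_K\Ad\varphi(x)$ is not constant, since $A\subseteq X_w$. Choose $x_0\in\Lambda$ at which its top homogeneous part does not vanish, and an $S$-unit $\pi$ with $|\pi|_v>1$ for all $v\in S_f$. For large $j$ we have $|F(x)|_v>1$ for all $x\in\pi^jx_0+\Lambda$ and all $v\in S_f$. This coset is Zariski dense, so it contains a point $x$ with $a=\varphi(x)\in X'$. Choose $k$ with $\exp(ky)\in\Gamma$. Then $H=\langle a,\exp(ky)\rangle\le\Gamma$ contains a subgroup of finite index in $G_1(\OO)$ and is unbounded at every $v\in S_f$.

The rest is a standard argument; compare \cite{LZ}. By strong approximation, the closure $\overline H$ of $H$ in $\prod_{v\in S_f}G_1(K_v)$ is open. An open unbounded subgroup of $G_1(K_v)$ is the whole group \cite{Prasad}, so $\overline H$ projects onto each factor. Its intersection with a factor is then open and normal, hence is the whole factor. So $H$ is dense in the product, which gives $G_1(\OO_S)=H\cdot G_1(\OO)$. Therefore $H$ has finite index.
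\end{proof}

This applies, in particular, to $G(\Phi,\OO_S)$ for every Chevalley group of an irreducible root system of rank at least two and every ring $\OO_S$ of $S$-integers in a number field.

\subsection{The number of generators}

Let $d(\Gamma)$ denote the least number of generators of $\Gamma$, and $d(\widehat\Gamma)$ the least number of topological generators of its profinite completion.

\begin{cor}
For the groups $\Gamma$ of Theorem~\ref{main} and of Corollaries~\ref{split} and~\ref{Sarith} we have $d(\widehat\Gamma)\le d(\Gamma)\le d(\widehat\Gamma)+2$.
\end{cor}
\begin{proof}
Let $H$ be a two-generator subgroup of finite index, and $H_0$ its normal core. Then $\Gamma$ is generated by $H$ and by lifts of $d(\widehat\Gamma)$ generators of $\Gamma/H_0$.
\end{proof}

\section{Cases that remain open}\label{open}

Our construction in $\Q$-rank one needs a semisimple element of infinite order that centralises a non-trivial unipotent element. A Hilbert modular group has no such element outside the virtually unipotent ones, and for it $C_z$ is trivial. The condition $(*)$ may also fail because of compact factors in $C_z(\R)$.

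\begin{prob}
Does Theorem~\ref{main} hold for all groups of $\Q$-rank one and real rank at least two\textup? In particular, does it hold for $\SL(2,\OO)$, where $\OO$ is the ring of integers of a real quadratic field\textup?
\end{prob}

Lemma~\ref{malcev} and the cyclic vector arguments rely on characteristic zero. A cocompact lattice has no non-trivial tandems at all. So the following two questions require other means.

\begin{prob}
Does Corollary~\ref{Sarith} hold over global function fields\textup?
\end{prob}

\begin{prob}
Does every irreducible cocompact lattice of higher rank contain a two-generator subgroup of finite index\textup?
\end{prob}

\end{document}
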